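\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\D{\mathbb{D}}
\def\RP{\mathbb{RP}^1}
\def\wh{\widehat}
\def\X{\mathcal{X}}
\def\PSL{\mathrm{PSL}(2,\mathbb{R})}

\begin{document}

\title[Rigidity of surface group actions]{Rigidity of surface group actions on the circle in class $C^2$ and below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An action of a closed surface group on the circle is maximal if its Euler number is extremal in the Milnor--Wood inequality. Ghys proved that, for $r\geq 3$, a maximal action of class $C^r$ is $C^r$-conjugate to a Fuchsian one. We prove this for $r=2$, and more generally as soon as the derivatives are absolutely continuous. The statement is false for continuous derivatives of bounded variation. When finitely many breaks are allowed, the action is conjugate to a piecewise projective one. We deduce an entropy rigidity theorem for geodesic currents. The proofs rest on a cohomological equation for an integrated form of the Schwarzian derivative.
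\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Presentation of the main result}

In one-dimensional dynamics, a topological invariant often determines a system up to a smooth change of coordinates and finitely many parameters. For a single diffeomorphism of the circle $\T=\R/\mathbb Z$ this invariant is the rotation number. For a surface group it is the Euler number.

Let $\Gamma$ be the fundamental group of a closed oriented surface $M$ of genus at least $2$. The Euler number of an action $\rho:\Gamma\to{\rm Homeo}_+(\T)$ satisfies the Milnor--Wood inequality $|{\rm eu}(\rho)|\leq|\chi(M)|$ ([Wo]; see [Gh5] for an introduction). The action is {\it maximal} when equality holds. The basic examples are the {\it Fuchsian} actions on $\RP$, given by discrete and faithful representations in $\PSL$. Matsumoto [Ma] proved that every maximal action is semi-conjugate to a Fuchsian one. Ghys showed that in class $C^2$ the semi-conjugacy is a homeomorphism [Gh1]. After a local result [Gh3], he proved in [Gh4] that a maximal action of class $C^r$, $r\geq3$, is $C^r$-conjugate to a Fuchsian action.

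Slightly below $C^2$ there is no such rigidity. A surface of variable negative curvature gives an action on its circle at infinity whose derivatives are in the Zygmund class, and which is not $C^1$-conjugate to a Fuchsian action (Hurder and Katok [HK]). This leaves the question: {\it does Ghys's theorem hold in class $C^2$, and where exactly does it stop?}

Hypotheses of class $C^2$ or weaker are familiar for the invariant foliations of a smooth Anosov flow ([HK], [Gh4]). There the smoothness and the hyperbolicity of the flow are part of the data. For an abstract action neither is given, and the Schwarzian derivative, on which the theorem for $r\geq3$ relies, requires three derivatives. To our knowledge the case $r=2$ has remained open.

A $C^1$-diffeomorphism $f$ is {\it of class $W^{2,p}$} if $\log Df$ is absolutely continuous with derivative in $L^p$. Thus $W^{2,1}$ means that $Df$ is absolutely continuous, and $W^{2,\infty}$ that it is Lipschitz. The complete statement of our result is Theorem 4.1. Its main case is the following.

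\medskip\noindent{\bf Theorem.} {\it Every maximal action of class $C^2$ is $C^2$-conjugate to a Fuchsian action. The same holds with $C^2$ replaced by $W^{2,p}$, for any $1\leq p\leq\infty$.}
\medskip

This is sharp: there is an infinite-dimensional family of maximal $C^1$ actions with derivatives of bounded variation, no two of which are $C^1$-conjugate (Appendix A). Theorem 4.1 also gives a $C^1$-conjugacy in the little Zygmund class, which is sharp by [HK]. Finally it covers actions with breaks, such as the piecewise linear ones of [Gh2]: a maximal action which is piecewise of class $C^2$ or $W^{2,p}$ is conjugate, in the same class, to a piecewise projective action.

The method comes from the work of Marmi, Moussa and Yoccoz [MMY] on generalized interval exchange maps. Following Herman [He], they use the Schwarzian derivative to turn a conjugacy equation into a linear cohomological equation. They recover the conjugacy from its solution, and then check finitely many gluing conditions. To reach $C^2$ conjugacies, they observe that a {\it primitive} of the Schwarzian derivative can do the same work ([MMY], Section 7). We integrate further, and use
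$$L_f(x,y)=\log\frac{f(y)-f(x)}{(y-x)\sqrt{Df(x)Df(y)}}\,.$$
This cocycle needs only one derivative. It still determines $f$ up to a M\"obius map. When $Df$ is absolutely continuous, its sum over a fine partition tends to zero. This is enough to solve
\begin{equation}\label{coh}
L_{\rho(g)}(x,y)=\Lambda(x,y)-\Lambda(\rho(g)x,\rho(g)y),\qquad g\in\Gamma,
\end{equation}
and to recover the conjugacy from $\Lambda$.

Several other ideas are borrowed. The general plan is that of Ghys [Gh4], also used by Deroin [De]: one builds projective charts from contracting elements, and proves that they do not depend on the direction of contraction. The cocycle $L_f$ is a logarithmic form of the Liouville cocycle ([Na], [EN]). Sums of cross-ratio distortions under weak regularity appear in [KO] and [HS], and the convergence of long compositions to M\"obius maps in [KV]. Averaging over paths to make lengths summable is a device of Deroin, Kleptsyn and Navas [DKN]. Here it takes the place of any hyperbolicity assumption.

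The regularity $W^{2,1}$ is what is needed for the following application. The definitions are given in Section 6.

\medskip\noindent{\bf Corollary.} {\it Let $\mu$ be a geodesic current on $M$, and let $m$ be a non-atomic measure on the circle at infinity which is conformal of dimension $\delta>0$ for $\mu$. If $\mu$ is absolutely continuous with respect to $m\otimes m$, then $\delta\mu$ is the Liouville current of a hyperbolic metric.}
\medskip

For the current of a negatively curved metric this is Katok's theorem [Ka]: the Liouville measure has maximal entropy only in constant curvature. Foulon [Fo] extended Katok's theorem to smooth contact Anosov flows in dimension three. The corollary requires no smooth flow.

\subsection{Open problems}

We leave two questions.

\smallskip\noindent{\bf 1.} {\it Classify the maximal actions with derivatives of bounded variation.} Section 6 suggests that they are described by signed geodesic currents.

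\smallskip\noindent{\bf 2.} {\it Describe the space of maximal piecewise projective actions.} By Theorem 4.1, it contains all the moduli of piecewise smooth maximal actions.

\subsection{Summary of the paper}

Section 2 recalls Matsumoto's theorem and collects the hyperbolic geometry that we need. Section 3 studies the cocycle $L_f$. In Section 4 we state the main theorem and prove that the semi-conjugacy is a quasisymmetric homeomorphism. In Section 5 we solve the cohomological equation and glue the resulting charts. Section 6 proves the Corollary, and Appendix A gives the non-rigid examples. Matsumoto's theorem is the only substantial external result used in the proof of Theorem 4.1.

\section{Background}

\subsection{Maximal actions}

Let $\D$ be the Poincar\'e disc, $d$ its distance, $o$ its center and $\partial\D$ its boundary, with arc length. Unless otherwise stated, an {\it arc} is closed, and is neither a point nor the whole circle. The {\it multiplicity} of a family of arcs is the largest number of them that contain a common point.

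\begin{theorem}[Matsumoto {[Ma]}]
Let $\rho$ be a maximal action. One can identify $\Gamma$ with a cocompact discrete group of orientation-preserving isometries of $\D$ so that there is a continuous monotone map $h:\T\to\partial\D$ of degree one with $h\circ\rho(g)=g\circ h$ for all $g\in\Gamma$.
\end{theorem}

For an arc $I\subset\partial\D$ we write $\wh I=h^{-1}(I)$. It is an arc of $\T$, and $\rho(g)\wh I=h^{-1}(gI)$.

\subsection{Shells in a Fuchsian group}

For $\xi\in\partial\D$ and an integer $t\geq0$, let $z(\xi,t)$ be the point at distance $t$ from $o$ in the direction of $\xi$. Fix $R$ such that every point of $\D$ is within distance $R$ of $\Gamma o$. Choose $\gamma(\xi,t)\in\Gamma$ with
$$d\big(\gamma(\xi,t)^{-1}o,\,z(\xi,t)\big)\leq R .$$
For an arc $J$ and $K\geq R$, define a {\it shell} and a finite set of {\it steps} by
\begin{align*}
\Sigma_K(J,t)&=\{\gamma\in\Gamma:\ d(\gamma^{-1}o,z(\xi,t))\leq K\text{ for some }\xi\in J\},\\
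S_K&=\{s\in\Gamma:\ d(o,so)\leq 2K+1\}.
\end{align*}
Note that $\gamma(\xi,t+1)\gamma(\xi,t)^{-1}\in S_R$.

\begin{lemma}\label{shell}
Let $I,J$ be disjoint arcs of $\partial\D$ and $K\geq R$. The following hold, with constants independent of $t$.
\begin{enumerate}
\item For $\gamma\in\Sigma_K(J,t)$ one has $C^{-1}e^{-t}\leq|\gamma'|\leq Ce^{-t}$ on $I$.
\item The arcs $\gamma I$, $\gamma\in\Sigma_K(J,t)$, have bounded multiplicity. So do the arcs $\rho(\gamma)\wh I$.
\item Any two elements of $\Sigma_K(J,t)$ are joined by a {\rm chain}, that is, a sequence of distinct elements $\gamma_0,\dots,\gamma_n$ of $\Sigma_K(J,t)$ with $\gamma_{i+1}\gamma_i^{-1}\in S_K$.
\item If $g^{-1}\xi\in J$ and $K\geq R+d(o,go)$, then $\gamma(\xi,t)g\in\Sigma_K(J,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\gamma'(x)|=P(\gamma^{-1}o,x)$, where $P(z,x)=(1-|z|^2)/|x-z|^2$. The function $\log P(\cdot,x)$ is $1$-Lipschitz for $d$. For $\xi\in J$ and $x\in I$, the value $P(z(\xi,t),x)$ is comparable to $e^{-t}$. This proves (1).

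If $y\in\gamma I$, then $P(\gamma o,y)=|(\gamma^{-1})'(y)|\geq C^{-1}e^t$. Also $1-|\gamma o|$ is comparable to $e^{-t}$. Hence $|y-\gamma o|=O(e^{-t})$, and $\gamma o$ is at bounded hyperbolic distance from $z(y,t)$. As $\Gamma$ is discrete, only boundedly many $\gamma$ qualify. This proves (2).

For (3), let $\xi,\xi'\in J$ be directions associated with the two elements. Go from $\xi$ to $\xi'$ through points $\xi_i\in J$ such that consecutive points $z(\xi_i,t)$ are at distance at most $1$. Use the elements $\gamma(\xi_i,t)$ as intermediate terms, and erase the loops.

For (4), the point $(\gamma(\xi,t)g)^{-1}o$ is within $R$ of $g^{-1}z(\xi,t)$, which lies at time $t$ on the ray from $g^{-1}o$ to $g^{-1}\xi$. The distance between two rays with the same endpoint does not increase with time. So $g^{-1}z(\xi,t)$ is within $d(o,go)$ of $z(g^{-1}\xi,t)$.
\end{proof}

\begin{lemma}\label{zoom}
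There are $c>0$ and finitely many pairs $(I,J)$ of disjoint arcs with the following property. For every $x\in\partial\D$ and every $t$, there are one of these pairs and $\beta\in\Sigma_R(J,t)$ such that $I$ contains the $2c$-neighborhood of $\beta^{-1}x$.
\end{lemma}

\begin{proof}
Take $\beta=\gamma(x,t)^{-1}$. The geodesic through $o$ and $x$ is sent by $\beta^{-1}$ to a geodesic with endpoints $\beta^{-1}x$ and, say, $\eta$. This geodesic contains $p=\beta^{-1}z(x,t)$, and $d(p,o)\leq R$. Hence its endpoints are at distance at least $4c$, where $c>0$ depends only on $R$.

The point $\beta^{-1}o$ is at distance $t$ from $p$ in the direction of $\eta$, so it is within $R$ of $z(\eta,t)$. Thus $\beta\in\Sigma_R(J,t)$ whenever $\eta\in J$. It remains to cover $\partial\D$ by finitely many arcs $J$ of length $c$, and to let $I$ be the complement of the open $c$-neighborhood of $J$.
\end{proof}

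\section{The integrated Schwarzian derivative}

\subsection{Definition of the cocycle}

A {\it piecewise $C^1$-diffeomorphism} is an orientation-preserving homeomorphism which is $C^1$, with positive derivative, on each of finitely many closed intervals covering its domain. Its {\it breaks} are the points where the one-sided derivatives differ. We write $Df$ for the right derivative.

For such a map and $x<y$, we define $L_f(x,y)$ as in the introduction. On $\T$ we use a lift of $f$ and require $y<x+1$. The chain rule gives
\begin{equation}\label{cocycle}
L_{f\circ g}(x,y)=L_f(gx,gy)+L_g(x,y).
\end{equation}
One has $L_f=0$ when $f$ is a M\"obius map. In general $|L_f(x,y)|$ is at most the oscillation of $\log Df$ on $[x,y]$. If $f$ is $C^3$, with Schwarzian derivative $Sf$, then
$$L_f(x,y)=-\tfrac1{12}\,Sf(x)\,(y-x)^2+o((y-x)^2).$$
For an arc or interval $A$ we put
$$\kappa_f(A)=\sup\{|L_f(x,y)|:\ [x,y]\subset A\}.$$

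\subsection{Relation between a map and its integrated Schwarzian derivative}

\begin{lemma}\label{recover}
Let $f$ be a piecewise $C^1$-diffeomorphism defined near $[a,b]$. Then
\begin{equation}\label{inv}
\lambda(y)=\int_b^y \frac{e^{-2L_f(a,z)}}{(z-a)^2}\,dz,\qquad a<y<b,
\end{equation}
is a M\"obius function of $f(y)$. In particular $L_\lambda=L_f$ on $(a,b)$, and $f$ is a M\"obius map on $[a,b]$ if $L_f=0$ there.
\end{lemma}

\begin{proof}
The integrand is $Df(a)Df(z)/(f(z)-f(a))^2$. Hence
$$\lambda(y)=\frac{Df(a)}{f(b)-f(a)}-\frac{Df(a)}{f(y)-f(a)}\,.$$
If $L_f=0$, then \eqref{inv} shows that $\lambda$ is also a M\"obius function of $y$.
\end{proof}

By \eqref{cocycle}, two maps with the same cocycle on an interval therefore differ by post-composition with a M\"obius map. The next lemma is a form of the real Koebe principle.

\begin{lemma}\label{koebe}
Assume that $b-a\leq1$ and $\kappa_f([a,b])\leq C$. Then $Df(x)\leq e^{4C}\varepsilon^{-2}Df(y)$ for all $x,y\in[a+\varepsilon,b-\varepsilon]$.
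\end{lemma}

\begin{proof}
Write $Df(a)Df(x)=e^{-2L_f(a,x)}(f(x)-f(a))^2/(x-a)^2$, and the same identity for $y$. If $x<y$, then $f(x)-f(a)<f(y)-f(a)$, and the inequality follows by division. If $x>y$, use $b$ instead of $a$.
\end{proof}

\subsection{The Schwarzian variation}

\begin{definition}
For a piecewise $C^1$-diffeomorphism $f$ of $\T$, let $v_f(\delta)$ be the supremum of $\sum_i\kappa_f(A_i)$ over finite families of disjoint arcs of length at most $\delta$ which contain no break of $f$. We say that $f$ has {\it bounded Schwarzian variation} if $v_f(1)<\infty$, and {\it vanishing Schwarzian variation} if $v_f(\delta)\to0$ as $\delta\to0$.
\end{definition}

The second property implies the first. Indeed $\kappa_f$ is bounded, and a disjoint family contains at most $1/\delta$ arcs longer than $\delta$.

A continuous function $u$ is in the {\it Zygmund class} if $u(x+\tau)+u(x-\tau)-2u(x)=O(\tau)$ uniformly in $x$. It is in the {\it little Zygmund class} if this holds with $o(\tau)$.

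\begin{proposition}\label{classes}
Let $u=\log Df$.
\begin{enumerate}
\item If $u$ has bounded variation, or is in the Zygmund class, then $f$ has bounded Schwarzian variation.
\item If $f$ is piecewise of class $W^{2,1}$, or $u$ is in the little Zygmund class, then $f$ has vanishing Schwarzian variation.
\end{enumerate}
\end{proposition}

\begin{proof}
The case of bounded variation follows from $\kappa_f(A)\leq{\rm osc}_A u$. For the other cases, let $[x,y]$ contain no break. Let $\bar u$ be the affine function equal to $u$ at $x$ and $y$, and let $\Delta=u(y)-u(x)$. Then $e^{L_f(x,y)}$ is the mean value on $[x,y]$ of $\exp\big(u-\frac12(u(x)+u(y))\big)$. With $\bar u$ in place of $u$ this mean value is $\sinh(\Delta/2)/(\Delta/2)$, which lies between $1$ and $e^{\Delta^2/24}$. Hence
\begin{equation}\label{second}
|L_f(x,y)|\leq\max_{[x,y]}|u-\bar u|+\Delta^2/24 .
\end{equation}

Assume that $f$ is piecewise $W^{2,1}$, and let $N=Du\in L^1(\T)$, defined away from the breaks. For $z=x+\theta(y-x)$ and any constant $k$,
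$$u(z)-\bar u(z)=(1-\theta)\int_x^z(N-k)-\theta\int_z^y(N-k).$$
So, for an arc $A$ without breaks,
$$\kappa_f(A)\leq\inf_k\int_A|N-k|+\Big(\int_A|N|\Big)^2 .$$
Let $N_0$ be continuous, with modulus of continuity $\omega$ and $\|N-N_0\|_{L^1}<\varepsilon$. Summing over disjoint arcs gives
$$v_f(\delta)\leq\varepsilon+\omega(\delta)+\|N\|_{L^1}\sup_{|A|\leq\delta}\int_A|N| .$$
Thus $\limsup_{\delta\to0}v_f(\delta)\leq\varepsilon$, for every $\varepsilon>0$.

Assume now that $u$ is in the Zygmund class. Let $|u-\bar u|$ be maximal at $z$, and let $\tau$ be the distance from $z$ to the nearer endpoint of $[x,y]$. The function $u-\bar u$ vanishes at one of the points $z\pm\tau$. Therefore
$$\max|u-\bar u|\leq|u(z+\tau)+u(z-\tau)-2u(z)| .$$
Moreover $u$ is H\"older of exponent $2/3$, so $\Delta^2=O((y-x)^{4/3})$. By \eqref{second}, $\kappa_f(A)=O(|A|)$ in the Zygmund class and $\kappa_f(A)=o(|A|)$ in the little Zygmund class.
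\end{proof}

\section{The main theorem: statement and reduction to the minimal case}

\subsection{Statement of the Theorem}

Let $\X$ denote one of the classes $C^2$ or $W^{2,p}$, $1\leq p\leq\infty$. A homeomorphism of $\RP$ is {\it piecewise projective} if it is a M\"obius map on each of finitely many arcs covering $\RP$.

\begin{theorem}\label{main}
Let $\rho$ be a maximal action of $\Gamma$ by piecewise $C^1$-diffeomorphisms of $\T$.
\begin{enumerate}
\item If every $\rho(g)$ has bounded Schwarzian variation, then $\rho$ is conjugate to a Fuchsian action by a quasisymmetric homeomorphism.
\item If every $\rho(g)$ has vanishing Schwarzian variation, there is a piecewise $C^1$-diffeomorphism $H:\T\to\RP$ such that every $H\rho(g)H^{-1}$ is piecewise projective. If $\rho$ is piecewise of class $\X$, so is $H$.
\item If moreover no $\rho(g)$ has a break, there is a $C^1$-diffeomorphism $H:\T\to\RP$ such that $H\rho H^{-1}$ is Fuchsian. If $\rho$ is of class $\X$, so is $H$.
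\end{enumerate}
\end{theorem}

With Proposition \ref{classes}, this contains the Theorem of the introduction. In the rest of this section every $\rho(g)$ has bounded Schwarzian variation, and we prove part (1).

\subsection{Good directions}

A nonnegative function $\Theta$ on the arcs of $\T$ is {\it summable} if $\sum_i\Theta(A_i)$ is bounded over all finite families of disjoint arcs. The following functions are summable: any finite measure; the function equal to $1$ when $A$ meets a given finite set and to $0$ otherwise; and each $\kappa_{\rho(g)}$.

A finite family of arcs of multiplicity $n$ splits into at most $2n$ families of disjoint arcs. Indeed, set aside the arcs through one point; the others are intervals, and can be colored with $n$ colors. So Lemma \ref{shell} (2) gives, for disjoint arcs $I,J$ and summable $\Theta$,
\begin{equation}\label{sum}
\sup_t\sum_{\gamma\in\Sigma_K(J,t)}\Theta(\rho(\gamma)\wh I)<\infty .
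\end{equation}

\begin{lemma}\label{good}
Let $\Theta$ be summable and $I$ an arc of $\partial\D$. For Lebesgue almost every $\xi\notin I$,
\begin{equation}\label{decay}
\Theta\big(\rho(\gamma(\xi,t))\wh I\big)=O(e^{-t/2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $J$ be an arc disjoint from $I$. For $\xi\in J$, let $\Phi_t(\xi)$ be the sum of $\Theta(\rho(\gamma)\wh I)$ over all $\gamma$ with $d(\gamma^{-1}o,z(\xi,t))\leq R$. A given $\gamma$ contributes only on a set of directions of length $O(e^{-t})$. By \eqref{sum}, $\int_J\Phi_t=O(e^{-t})$. Hence $\sum_te^{t/2}\Phi_t$ is finite almost everywhere on $J$.
\end{proof}

Let $B_K$ be the finite set of breaks of the maps $\rho(s)$, $s\in S_K$. We call the pair $(I,\xi)$ {\it good} if $\xi\notin I$ and \eqref{decay} holds for
$$\Theta(A)=\sum_{s\in S_R}\kappa_{\rho(s)}(A)+{\bf 1}_{\{A\cap B_R\neq\emptyset\}} .$$
For a good pair, the arc $\rho(\gamma(\xi,t))\wh I$ avoids $B_R$ when $t$ is large.

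\subsection{Bounded distortion}

\begin{proposition}\label{bdd}
Let $I,J$ be disjoint arcs. Then $\kappa_{\rho(\gamma)}(\wh I)$ is bounded, uniformly in $t$ and $\gamma\in\Sigma_R(J,t)$.
\end{proposition}

\begin{proof}
By \eqref{cocycle},
$$\kappa_{\rho(s\gamma)}(\wh I)\leq\kappa_{\rho(\gamma)}(\wh I)+\kappa_{\rho(s)}(\rho(\gamma)\wh I).$$
Choose $\xi\in J$ such that $(I,\xi)$ is good. Applying this inequality along the sequence $\gamma(\xi,t)$, we get from \eqref{decay} a bound for $\kappa_{\rho(\gamma(\xi,t))}(\wh I)$. Now join $\gamma(\xi,t)$ to $\gamma$ by a chain, and apply the same inequality along it. The elements of the chain are distinct, so the total increase is bounded by \eqref{sum}.
\end{proof}

\subsection{Proof of part (1)}

Let $x\in\partial\D$, let $\delta>0$ be small, and consider
$$A=[x-\delta,x],\qquad A'=(x,x+\delta].$$
Below, $c_1,c_2,c_3$ are positive constants independent of $x$ and $\delta$.

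For each $t$, Lemma \ref{zoom} provides $(I,J)$ and $\beta$. Let $U$ be the $c$-neighborhood of $\beta^{-1}x$. By Lemma \ref{shell} (1), $\beta U$ contains the $c_1e^{-t}$-neighborhood of $x$. Choose $t$ with $c_1e^{-t-1}<\delta\leq c_1e^{-t}$. Then $\beta^{-1}A$ and $\beta^{-1}A'$ lie in $U$ and have length at least $c_2$.

As $h$ is uniformly continuous and onto, their preimages under $h$ have length at least $c_3$. For the same reason these preimages are at distance at least $c_3$ from the endpoints of $\wh I$. By Proposition \ref{bdd} and Lemma \ref{koebe}, $\rho(\beta)$ has uniformly bounded distortion on their union. Therefore
\begin{equation}\label{qs}
C^{-1}\,|h^{-1}(A')|\leq|h^{-1}(A)|\leq C\,|h^{-1}(A')| .
\end{equation}
As $\delta\to0$, the length of $h^{-1}(A')$ tends to $0$, while $h^{-1}(A)$ contains $h^{-1}(x)$. So $h^{-1}(x)$ is a point, and $h$ is a homeomorphism. Then \eqref{qs} says that $h^{-1}$ is quasisymmetric. \hfill$\Box$

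\section{Proof: the projective structure}

In this section every $\rho(g)$ has vanishing Schwarzian variation. By part (1), $h$ is a homeomorphism.

\subsection{The cohomological equation along a ray}

Let $(I,\xi)$ be a good pair, with $\wh I=[a,b]$. Write
$$f_t=\rho(\gamma(\xi,t)),\qquad f_{t+1}=\rho(s_t)\circ f_t,\qquad s_t\in S_R .$$
By \eqref{cocycle},
$$L_{f_{t+1}}(x,y)-L_{f_t}(x,y)=L_{\rho(s_t)}(f_tx,f_ty).$$
On $\wh I$ the right-hand side is uniformly $O(e^{-t/2})$, and it is continuous for large $t$. So $L_{f_t}$ converges uniformly on $\wh I$ to a function $\Lambda$. Define
$$\lambda(y)=\int_b^y\frac{e^{-2\Lambda(a,z)}}{(z-a)^2}\,dz,\qquad a<y<b .$$
We call $\lambda$ the {\it chart} of $(I,\xi)$. It is a piecewise $C^1$-diffeomorphism on each compact subinterval of $(a,b)$. It is $C^1$ if the action has no breaks.

The maps associated with $f_t$ by \eqref{inv} converge to $\lambda$, and their right derivatives converge to $D\lambda$. By Lemma \ref{recover},
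\begin{equation}\label{chart}
L_\lambda=\Lambda=\lim_{t\to\infty}L_{f_t}\qquad\text{on }(a,b).
\end{equation}
By Lemma \ref{good}, every arc of $\T$ lies in the domain of some chart.

\subsection{Independence of the direction}

\begin{proposition}\label{indep}
Let $\lambda,\lambda'$ be the charts of good pairs $(I,\xi)$, $(I',\xi')$, and let $g\in\Gamma$. Let $A$ be an arc in the domain of $\lambda$ such that $\rho(g)A$ is in the domain of $\lambda'$. Then $\lambda'\circ\rho(g)\circ\lambda^{-1}$ is piecewise projective on $\lambda(A)$, with finitely many pieces. It is a M\"obius map if the action has no breaks.
\end{proposition}

\begin{proof}
Neither $\xi$ nor $g^{-1}\xi'$ belongs to $h(A)$. Choose an arc $J$ which contains both and is disjoint from $h(A)$. Let $K=R+d(o,go)$. By Lemma \ref{shell} (3) and (4), there is for each $t$ a chain in $\Sigma_K(J,t)$
$$\gamma_0=\gamma(\xi,t),\ \gamma_1,\ \dots,\ \gamma_n=\gamma(\xi',t)\,g ,$$
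with steps $\sigma_i=\gamma_{i+1}\gamma_i^{-1}\in S_K$. For $[x,y]\subset A$, the cocycle relation gives
\begin{equation}\label{chain}
L_{\rho(\gamma_n)}(x,y)-L_{\rho(\gamma_0)}(x,y)=\sum_{i<n}L_{\rho(\sigma_i)}\big(\rho(\gamma_i)x,\rho(\gamma_i)y\big).
\end{equation}
By \eqref{chart} and \eqref{cocycle}, the left-hand side tends to $L_{\lambda'\circ\rho(g)}(x,y)-L_\lambda(x,y)$ as $t\to\infty$.

We now estimate the right-hand side. By Lemma \ref{shell} (2), the arcs $\rho(\gamma_i)A$ have multiplicity at most some $n_0$, independent of $t$. By Lemma \ref{shell} (1) and the uniform continuity of $h^{-1}$, their lengths are at most some $\delta_t$, with $\delta_t\to0$.

Let $F_t$ be the set of $x\in A$ such that $\rho(\gamma_i)x\in B_K$ for some $i$. It has at most $n_0\cdot\#B_K$ elements. Along a subsequence, $F_t$ converges to a finite set $F\subset A$. This set is empty if the action has no breaks.

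Let $[x,y]\subset A\setminus F$. For large $t$ in the subsequence, no arc $\rho(\gamma_i)[x,y]$ meets $B_K$. Split these arcs into $2n_0$ disjoint families. The right-hand side of \eqref{chain} is then at most
$$2n_0\sum_{s\in S_K}v_{\rho(s)}(\delta_t)$$
in absolute value, and this tends to $0$. Hence $L_{\lambda'\circ\rho(g)}=L_\lambda$ on each component of $A\setminus F$. We conclude by Lemma \ref{recover}.
\end{proof}

When there are no breaks, the case $g=1$ shows that $\Lambda(x,y)$ does not depend on the good pair. The general case then says that $\Lambda$ solves \eqref{coh}.

\subsection{Smoothness of the charts}

\begin{lemma}\label{smooth}
Assume that $\rho$ is of class $\X$ (resp.\ piecewise of class $\X$), and let $I$ be an arc. For almost every $\xi\notin I$, the chart of $(I,\xi)$ is of class $\X$ (resp.\ piecewise of class $\X$) on compact subintervals of its domain.
\end{lemma}

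\begin{proof}
Write $Nf=D\log Df$. Let $B$ be a finite set such that each $\rho(s)$, $s\in S_R$, is of class $\X$ on every arc avoiding $B$. By Lemma \ref{good}, for almost every $\xi$ the pair $(I,\xi)$ is good and \eqref{decay} also holds for
$$\Theta(A)=|A|+\sum_{s\in S_R}\int_A|N\rho(s)|+{\bf 1}_{\{A\cap B\neq\emptyset\}} .$$
Choose $t_0$ such that $f_t(\wh I)$ avoids $B$ for $t\geq t_0$. On $A_0=f_{t_0}(\wh I)$, the maps $\varphi_t=f_t\circ f_{t_0}^{-1}$, $t\geq t_0$, are of class $\X$, and
\begin{equation}\label{series}
N\varphi_t=\sum_{t_0\leq i<t}\big(N\rho(s_i)\circ\varphi_i\big)\,D\varphi_i .
\end{equation}

The term of index $i$ has $L^1$ norm $O(e^{-i/2})$, so the series converges in $L^1(A_0)$. In particular $\log D\varphi_t$ has bounded oscillation, and
$$\sup D\varphi_i\leq C\,|\varphi_i(A_0)|=O(e^{-i/2}).$$
The $L^p$ norm of the term of index $i$ is at most $\|N\rho(s_i)\|_{L^p}(\sup D\varphi_i)^{1-1/p}$. So the series converges in $L^p$ when $\X=W^{2,p}$. When $\X=C^2$ its terms are continuous, and it converges uniformly.

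Rescale $\varphi_t$ affinely so that its image is $[0,1]$. The rescaled maps converge in $C^1$ to a diffeomorphism $\varphi$ of class $\X$. By \eqref{chart}, $L_{\varphi\circ f_{t_0}}=L_\lambda$. By Lemma \ref{recover}, $\lambda$ is a M\"obius function of $\varphi\circ f_{t_0}$, which has the required regularity.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

When $\rho$ is (piecewise) of class $\X$, we use only charts given by Lemma \ref{smooth}.

\smallskip
{\it Part} (2). Cut $\T$ into three arcs $A_j$, and $\RP$ into three arcs $A'_j$ in the same cyclic order. Let $\lambda_j$ be a chart defined near $A_j$. Define $H$ on $A_j$ as $\lambda_j$ followed by an orientation-preserving M\"obius map from $\lambda_j(A_j)$ onto $A_j'$. Then $H$ has the required regularity. By Proposition \ref{indep}, every $H\rho(g)H^{-1}$ is piecewise projective.

\smallskip
{\it Part} (3). By Proposition \ref{indep}, the charts form a projective atlas on $\T$ which is preserved by $\rho$. Let $\mathcal D:\R\to\RP$ be its developing map. It is a local diffeomorphism with the regularity of the charts, and
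$$\mathcal D(x+1)=T\,\mathcal D(x)$$
for some $T\in\PSL$. The only gluing condition to check is $T=1$.

Let $g\neq1$. As $h$ is a homeomorphism, $\rho(g)$ has a topologically attracting fixed point. Let $x\in\R$ be a lift of this point, and $\tilde g$ the lift of $\rho(g)$ which fixes $x$. Then $\mathcal D\circ\tilde g=G\circ\mathcal D$ for some $G\in\PSL$. The point $\mathcal D(x)$ attracts a two-sided neighborhood under $G$, so it is the unique attracting fixed point of $G$.

Since $\tilde g$ commutes with $x\mapsto x+1$, the element $G$ commutes with $T$. Hence $T$ fixes $\mathcal D(x)$. The attracting fixed points of $\Gamma$ are dense in $\partial\D$, so $T$ has infinitely many fixed points, and $T=1$.

Thus $\mathcal D$ induces a covering $H:\T\to\RP$. Any two points of $\T$ lie in the domain of one chart, and on this domain $H$ is a M\"obius function of the chart. So $H$ is injective, and is a diffeomorphism. The action $H\rho H^{-1}$ takes its values in $\PSL$ and is topologically conjugate to the action of $\Gamma$ on $\partial\D$. It is therefore faithful and discrete. \hfill$\Box$

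\section{Geodesic currents}

\subsection{Conformal measures}

Identify $\Gamma$ with a Fuchsian group acting on $\D$. A {\it geodesic current} is a $\Gamma$-invariant, locally finite, positive measure $\mu$ on the space of unoriented geodesics, that is, of pairs of distinct points of $\partial\D$ ([Bo]).

For $g\neq1$, the intersection number $i(\mu,g)$ is the measure of the set of geodesics crossing a half-open fundamental segment of the axis of $g$. The {\it Liouville current} of a hyperbolic metric on $M$ is normalized so that $i(\mu,g)$ is the length of the closed geodesic of $g$. We use the following theorem of Otal [Ot]: {\it a current is determined by the numbers $i(\mu,g)$, $g\neq1$.}

Call $z\in\D$ {\it generic} if $\mu$-almost every geodesic misses it. Almost every point is generic, and we assume that $o$ is. For generic $z,w$ and $x\in\partial\D$, define the Busemann function
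\begin{equation}\label{bus}
b_x(z,w)=\int\Big({\bf 1}_{\{\ell\text{ separates }z\text{ from }x\}}-{\bf 1}_{\{\ell\text{ separates }w\text{ from }x\}}\Big)\,d\mu(\ell).
\end{equation}
Only geodesics meeting the segment $[z,w]$ contribute, and they form a compact set. The function $b$ is $\Gamma$-invariant, and $b_x(z,w)+b_x(w,w')=b_x(z,w')$.

A probability measure $m$ on $\partial\D$ is {\it conformal of dimension $\delta$} for $\mu$ if, for all $g\in\Gamma$ and all Borel sets $E$,
$$m(gE)=\int_Ee^{\delta\,b_x(o,g^{-1}o)}\,dm(x).$$

\subsection{Proof of the Corollary}

The support of $m$ is invariant, hence is the whole circle. As $m$ has no atoms, its distribution function is a homeomorphism from $\partial\D$ to $\T$. It conjugates the action of $\Gamma$ to a maximal action $\rho$. Identifying the two circles, we have
\begin{equation}\label{RN}
\log D\rho(g)(x)=\delta\,b_x(o,g^{-1}o).
\end{equation}

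As a function of $x$, the integrand in \eqref{bus} is a step function with jumps of size $2$ at the endpoints of $\ell$. So $x\mapsto b_x(z,w)$ has bounded variation. Its derivative is dominated by twice the distribution of the endpoints of the geodesics meeting $[z,w]$. By hypothesis, this distribution is absolutely continuous with respect to $m$. Hence $\rho$ is of class $W^{2,1}$.

By Theorem \ref{main}, $\rho$ is $C^1$-conjugate to the Fuchsian action of some hyperbolic metric. Let $l(g)$ denote the lengths of its closed geodesics. If $x$ is the attracting fixed point of $g$, then $\log D\rho(g)(x)=-l(g)$.

On the other hand, since $gx=x$, the number $b_x(z,g^{-1}z)$ does not depend on the generic point $z$. The axis of $g$ is not an atom of $\mu$, so all but countably many of its points are generic. Taking $z$ on the axis gives $b_x(z,g^{-1}z)=-i(\mu,g)$. By \eqref{RN}, $i(\delta\mu,g)=l(g)$ for all $g\neq1$. Otal's theorem concludes the proof. \hfill$\Box$

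\appendix
\section{Non-rigid actions with derivatives of bounded variation}

\begin{proposition}
To every smooth metric $\sigma$ of negative curvature on $M$ one can associate a maximal action $\rho_\sigma$ by $C^1$-diffeomorphisms whose derivatives have bounded variation. If $\rho_\sigma$ and $\rho_{\sigma'}$ are $C^1$-conjugate, then $\sigma$ and $\sigma'$ are isometric up to a constant factor. If $\rho_\sigma$ is $C^1$-conjugate to a Fuchsian action, then $\sigma$ has constant curvature.
\end{proposition}

\begin{proof}
Let $\delta$ be the topological entropy of the geodesic flow of $\sigma$, and $m$ the Patterson--Sullivan measure on the circle at infinity. It has no atoms and has full support. It is conformal of dimension $\delta$ for the Busemann functions $b_x$ of $\sigma$. Its distribution function conjugates the boundary action to a maximal action $\rho_\sigma$ satisfying \eqref{RN}. The functions $x\mapsto b_x(z,w)$ are continuous, so $\rho_\sigma$ is of class $C^1$.

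By Crofton's formula (see [Ot]), the distance between two points of the universal cover is the measure of the set of $\sigma$-geodesics which separate them, for the Liouville current of $\sigma$. Thus $b_x$ is given by \eqref{bus}, with $\sigma$-geodesics. As in Section 6, it has bounded variation in $x$.

The derivative of $\rho_\sigma(g)$ at its attracting fixed point is $e^{-\delta\,l_\sigma(g)}$, where $l_\sigma(g)$ is the length of the closed $\sigma$-geodesic of $g$. These numbers are invariant under $C^1$-conjugacy, and they give the marked length spectrum of $\delta^2\sigma$. For a Fuchsian action they give that of the corresponding hyperbolic metric. Both assertions now follow from the theorem of Otal [Ot] and Croke [Cr]: a negatively curved metric on $M$ is determined up to isometry by its marked length spectrum.
\end{proof}

\end{document}
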